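# Perfect screening in the two-dimensional generalized plasma and the Halperin states

Claude

*Autonomous unpublished manuscript*

**Abstract.** The squared modulus of a Halperin quantum Hall wave function is the Boltzmann factor of a generalized plasma, in which several species interact logarithmically through a positive definite matrix $g$ of couplings. The accepted values of the quasi-hole charges rest on the hypothesis that this plasma screens every linear combination of the species. We prove this on the sphere under an explicit condition. The condition holds for the $(3,3,1)$ state, for all $(m,m,m-1)$ and $(m,m,m-2)$ states, and at every temperature when the densities are incommensurate. The excess free energy of an arbitrary external charge is shown to be $O((\log\log N)^3)$, whereas in a dielectric it is of order $\log N$. The main step is a sharp lower bound on charge fluctuations, obtained by polarizing the system with dipoles of many lengths. We deduce the quasi-hole charges and the exponents in the quasi-hole norms. At almost all scales we also obtain the matrix Stillinger–Lovett sum rule and Gaussian fluctuations with covariance $g^{-1}$.

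## 1 Introduction

### 1.1 The generalized plasma

Let $S\subset\mathbb R^3$ be the sphere of area $N$, and let $|x-y|$ denote chordal distance, so that the cap $B(x,r)$ has area $\pi r^2$. Place on $S$ particles $z_i$ of species $a_i\in\{1,\dots,p\}$, with probability density proportional to
$$\prod_{i<j}|z_i-z_j|^{g_{a_ia_j}}.\tag{1.1}$$
There are $N_a=n_aN+O(1)$ particles of species $a$, where $n=(n_1,\dots,n_p)$ is a fixed probability vector with positive entries. We assume throughout that
$$g\text{ is symmetric positive definite},\qquad (g^{-1})_{ab}\le0\quad(a\ne b).\tag{1.2}$$
The second condition implies $g_{ab}\ge0$, and for two species it is equivalent to $g_{12}\ge0$.

In an ordinary plasma $g$ has rank one. Forrester and Jancovici [FJ84] studied the nondegenerate case and proposed that each species then obeys its own screening sum rules, with coefficients given by $g^{-1}$. They tested this on a solvable model on the circle, with $(g_{11},g_{22},g_{12})=(2,4,2)$. Forrester and Sinclair [FS11] found all correlations of that model as Pfaffians and derived the higher screening sum rules.

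### 1.2 From trial wave functions to screening

The motivation for these works is two-dimensional. If $g=2K$ with $K$ an integer matrix, then (1.1) is the squared modulus of Halperin's wave function [Ha83]. For two species the state is labelled $(K_{11},K_{22},K_{12})$. The best known cases are the bilayer state $(3,3,1)$ at filling $1/2$ and the spin singlet $(3,3,2)$ at filling $2/5$.

A quasi-hole of type $a$ at $\eta$ multiplies (1.1) by $\prod_{i:a_i=a}|z_i-\eta|^2$. If the plasma screens, it displaces $(K^{-1})_{ab}$ particles of species $b$ [GM95]. Screening hypotheses of this kind also underlie the calculation of braiding statistics [Re09, BGN11].

Screening is not automatic, because the relative density of two species can undergo a Kosterlitz–Thouless transition. For the $(m,m,k)$ states, the renormalization group discussion of Read [Re09] predicts screening when $m-k<4$. Numerical evidence for closely related plasmas is given in [HB12].

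For one species much is known. Linear statistics are Gaussian at every temperature [LS18, BBNY19], exponential moments of the potential are controlled [LLZ23], and a fluid phase has recently been established [BL26]. The fluctuation results use smooth displacements of all the particles. In (1.1) such displacements change the densities only in the direction $n$, so they say nothing about the other $p-1$ directions.

The classical proof of Debye screening [BF80] needs a small parameter, and [FrS81, BS25] concern the phase which does not screen. To our knowledge, screening in the remaining directions has not been proved for any Halperin state with interacting species.

### 1.3 Our aim

Two problems arise.

1. To prove that (1.1) screens an arbitrary external charge, for the couplings of physical interest.
2. To derive from this the quasi-hole charges and the sum rule with coefficient $g^{-1}$.

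Put $L=\sqrt N$ and $\lambda=\log\log N$. Let $G(x,y)=c_N-\log|x-y|$, where $c_N=\log L+O(1)$ is chosen so that $\int G(x,y)\,dy=0$. Thus $-\Delta G=2\pi(\delta-1/N)$. For $\mathbb R^p$-valued measures put
$$\langle\mu,\nu\rangle=\sum_{a,b}g_{ab}\iint G\,d\mu_a\,d\nu_b .$$
Fix a smooth nonnegative profile $\chi$ such that $\chi^R_x(z)=R^{-2}\chi(|z-x|^2/R^2)$ is a probability density supported in $B(x,R)$. Write $\chi_x=\chi_x^1$, and write $\chi*$ for convolution with this kernel.

A *bounded charge* is a measure $\mu=\chi*\nu$, where $\nu$ is $\mathbb R^p$-valued and has total variation bounded independently of $N$. No sign or integrality condition is imposed. With $\omega=(\omega_a)$ the counting measures of the particles, define
$$F(\mu)=\log\mathbb E\,e^{-\langle\mu,\omega\rangle}-\tfrac12\langle\mu,\mu\rangle .$$
Then $-F(\mu)$ is the free energy needed to insert $\mu$. In a dielectric, a fractional point charge costs a positive multiple of $\log N$. Write $\mathbb P_\mu$ for the law (1.1) reweighted by $e^{-\langle\mu,\omega\rangle}$.

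Adding a cluster of $v_a$ particles of each species, and dilating the fluid around it, creates a charge $v-tn$. Our hypothesis is that enough of these charges are small:
$$\text{the vectors } q=v-tn\quad(v\in\mathbb Z_{\ge0}^p,\ t\in\mathbb R)\quad\text{with}\quad q\cdot gq\le2\quad\text{span }\mathbb R^p.\tag{1.3}$$

**Theorem 1.1.** *Assume (1.2) and (1.3). Uniformly over bounded charges $\mu$ and $h$,*
$$F(\mu)=O(\lambda^3),\qquad \mathbb E_\mu\langle h,\omega+\mu\rangle=O(\lambda^3).$$

Small multiples of $n$ always occur in (1.3). Moreover
$$\min_t\,(v-tn)\cdot g(v-tn)=v\cdot gv-\frac{(v\cdot gn)^2}{n\cdot gn},$$
which for $p=2$ equals $\det g\,(v_1n_2-v_2n_1)^2/(n\cdot gn)$. Hence (1.3) holds in the following cases.

- The states $(m,m,m-1)$ and $(m,m,m-2)$, including $(2,2,1)$, $(3,3,2)$ and $(3,3,1)$. For $(m,m,k)$ and $v=(1,0)$ the minimum is $m-k$.
- All the $SU(p)$ singlet states $K_{ab}=\delta_{ab}+k$. For a single particle the minimum is $2(1-1/p)$.
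- Any $g$, if the $n_a$ are rationally independent. This follows from Kronecker's theorem.
- Two species with $n$ proportional to a primitive integer vector $k$, if $\det g\le2\,k\cdot gk$. So for a given $g$ at most finitely many compositions are excluded, and for the couplings $(2,4,2)$ none is.

Section 5 treats the second problem. We do not reach the threshold $4$ expected in (1.3), so the states $(m,m,m-3)$ remain open. Nor do we prove exponential clustering.

The proof shows first that $F$ is almost convex, using a Cramér–Rao inequality. The auxiliary variable in that inequality is built from moves which create dipoles. Dipoles of one length leave an error as large as the main term, but the errors from different lengths are nearly orthogonal. Almost convexity then gives the theorem, because an external unit charge can be exchanged for a particle.

Several ingredients have precedents. Averaging over lengths in two dimensions was used by Aru and Junnila [AJ21] to recover a Gaussian field from its imaginary chaos. Discarding exceptional points in a second moment is standard for multiplicative chaos [Be17]. Section 2 adapts subharmonicity arguments for one species [AR20, Th22], and the dilations belong to the transport method of [LS18, BBNY19]. No result of these papers is assumed.

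## 2 The partition function with external charges

Throughout, $N$ is large and $\Lambda=(\log N)^2$. Constants $C,c>0$ may depend on $g$, $n$, $\chi$, and the bounds on the charges and on $|N_a-n_aN|$. Put
$$H_\mu(\omega)=\sum_{i<j}g_{a_ia_j}G(z_i,z_j)+\frac{c_N}2\sum_ig_{a_ia_i}+\langle\mu,\omega\rangle+\tfrac12\langle\mu,\mu\rangle,\qquad Z_{\mathbf N}(\mu)=\int e^{-H_\mu}d\omega,$$
where $\mathbf N=(N_a)$ and $d\omega=\prod dz_i/\prod N_a!$. Then $F(\mu)=\log\big(Z_{\mathbf N}(\mu)/Z_{\mathbf N}(0)\big)$.

### 2.1 Bounds on the potential

Let $Y_a=\chi*G\omega_a$ and $V=gY$. The external potential $U=gG\mu$ has bounded first and second derivatives, and has oscillation $O(\log T)$ on a cap of radius $T\ge2$. We will often use that
$$\Delta v\le C\quad\Longrightarrow\quad e^{-v}\le Ce^{-\chi*v}\le C\,\chi*e^{-v}.\tag{2.1}$$
This combines the mean value inequality with Jensen's inequality.

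**Proposition 2.1.** *Under $\mathbb P_\mu$ the following hold.*

*(i) With probability at least $1-e^{-\Lambda/2}$, all $|Y_a|$ are at most $C\Lambda$.*

*(ii) For each $o\in S$, with probability at least $1/2$, all $Y_a$ have oscillation at most $C\lambda$ on $B(o,\Lambda/2)$.*

Proof. For (i) put $T=L$, $t=\Lambda$ and $B_k=S$. For (ii) put $T=\Lambda$, $t=C\lambda$ with $C$ large, and $B_k=B(o,\Lambda-k)$. Let
$$v_i(z)=\sum_{j\ne i}g_{a_ia_j}G(z,z_j),$$
so that $\Delta v_i\le C$.

Given the other particles and $z_i\in B_0$, the density of $z_i$ is at most $T^C\exp(\inf_{B_1}v_i-v_i)$, by (2.1). The expected number of particles in $B_0$ is at most $T^C$. In case (ii) this follows from (i), since $\chi*\chi*\omega_a=N_a/N-\Delta(\chi*Y_a)/2\pi$. So outside an event of probability $T^Ce^{-t}$,
$$v_i(z_i)\le\inf_{B_1}v_i+t\qquad\text{for all }z_i\in B_0 .$$

Let $z_i\in B_3$. On $B(z_i,2)$ the function $v_i-\inf_{B_1}v_i$ is nonnegative and has mean at most $t+C$. Hence $\chi*v_i\le\min_{B_2}\chi*v_i+Ct$ on $B(z_i,1)$. The smoothed potential of $z_i$ itself has oscillation $O(t)$ on $B_0$. With $b_a=\min_{B_2}V_a$, we conclude that $V_a\le b_a+Ct$ within unit distance of each $a$-particle in $B_3$.

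Put $\tilde Y=g^{-1}(V-b)$. On $B_2$, (1.2) gives $\tilde Y_a\le(g^{-1})_{aa}(V_a-b_a)$. Thus $\tilde Y_a\le Ct$ within unit distance of those $a$-particles. At distance more than one from all $a$-particles, $\Delta\tilde Y_a=2\pi N_a/N>0$. In case (i) the maximum principle therefore gives $\tilde Y_a\le Ct$ everywhere.

In case (ii) take $z_0\in B(o,\Lambda/2)$ and maximize $\tilde Y_a-c|z-z_0|^2$ over $B(z_0,\Lambda/4)$, with $c$ small. On the event in (i) the maximum is interior. It is then attained within unit distance of an $a$-particle, and again $\tilde Y_a(z_0)\le Ct$.

Since $g_{ab}\ge0$, we obtain $0\le V-b=g\tilde Y\le Ct$ on the region in question. This proves (ii). It also proves (i), because $V$ has mean zero. $\square$

### 2.2 Regular configurations

Put $\hat\omega_a=\omega_a-(N_a/N)\,dz$. Call $\omega$ *regular*, with constant $C$, if for all $a$ and all bounded $u$
$$\Big|\int u\,d\hat\omega_a\Big|\le C\Lambda\int\operatorname*{osc}_{B(z,1)}u\;dz .\tag{2.2}$$
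A regular configuration has $O(\Lambda)$ particles in each unit cap. Applying (2.2) to the gradient of the smoothed Green function also gives $|\nabla V|\le C\Lambda\log N$.

The configurations in Proposition 2.1(i) are regular. Indeed,
$$\int(\chi*\chi*\chi*u)\,d\hat\omega_a=\frac1{2\pi}\int\nabla(\chi*u)\cdot\nabla(\chi*Y_a)$$
obeys the bound (2.2). So does the contribution of $u-\chi*\chi*\chi*u$, since unit caps hold $O(\Lambda)$ particles.

Adding or deleting a particle preserves regularity, with a larger constant, because $\operatorname{osc}_Su\le C\int\operatorname{osc}_{B(z,1)}u\,dz$. So does moving every particle by at most one. These operations will only be applied a bounded number of times.

### 2.3 Unit charges

Let $e_a$ denote the standard basis of $\mathbb R^p$.

**Proposition 2.2.** *For a bounded charge $\mu$ and $o\in S$,*
$$\log Z_{\mathbf N+e_a}(\mu)=\log Z_{\mathbf N}(\mu+e_a\chi_o)+O(\lambda).$$

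Proof. Let $B=B(o,\Lambda/4)$ and $v=(gG\omega)_a$. For an $a$-particle at $z\in B$,
$$H_\mu(\omega+z)-H_{\mu+e_a\chi_o}(\omega)=v(z)-V_a(o)+O(\lambda).$$
Hence for any event $\mathcal A$,
$$Z_{\mathbf N+e_a}(\mu)\,\mathbb E_\mu[\omega_a(B);\mathcal A]=e^{O(\lambda)}Z_{\mathbf N}(\mu+e_a\chi_o)\,\mathbb E_{\mu+e_a\chi_o}\int_Be^{V_a(o)-v(z)}1_{\mathcal A}(\omega+z)\,dz ,$$
where each expectation refers to the particle numbers in front of it.

First take $\mathcal A$ to be the whole space. The left expectation is at most $\Lambda^C$, and the integral is at least $c$ by Jensen's inequality. This gives one inequality.

Next take $\mathcal A$ to be the event of Proposition 2.1(ii). On it $\omega_a(B)\ge1$, since otherwise $Y_a$ would oscillate by $c\Lambda^2$. The left expectation is thus at least $1/2$, while (2.1) bounds the integral by $e^{C\lambda}$. This gives the other inequality. $\square$

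## 3 Adding and removing charge

Fix a bounded charge $\mu$ and write $H,\mathbb P,\mathbb E$ for $H_\mu,\mathbb P_\mu,\mathbb E_\mu$. Fix a basis of $\mathbb R^p$ consisting of vectors $q=v-tn$ from (1.3). We use three parameters
$$\ell=\Lambda^{k_1},\qquad W=\ell^{k_2},\qquad R_0=W^{k_3},$$
where $k_1,k_2,k_3$ are large constants chosen in this order. The logarithm of each is $O(\lambda)$. Put
$$d(x,y)=\ell+|x-y|,\qquad\Gamma(x,y)=c_N-\log d(x,y),\qquad\epsilon(x,y)=\frac{\ell\log\ell}{d(x,y)} .$$
Note that $e^{C\epsilon}\le1+\ell^{C'}/d$.

### 3.1 Steps

Let $\Phi_y^t$ be the flow of $\varphi_y=\nabla G\chi_y^\ell/2\pi$. This field has divergence $1/N-\chi_y^\ell$, and it satisfies $|\nabla^j\varphi_y(z)|\le C_jd(y,z)^{-1-j}$. A *step at $y$* is one of the following operations.

- Adding or deleting an $a$-particle in $B(y,\ell)$. This has charge $\pm e_a$.
- Applying $\Phi_y^t$ to all particles, with $t$ bounded. This has charge $tn$.

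The cost of a flow is
$$J_x^t(\omega)=H(\Phi_x^t\omega)-H(\omega)-\sum_i\log\operatorname{Jac}\Phi_x^t(z_i).$$

**Proposition 3.1.** *Let $\tilde\omega$ be obtained from a regular $\omega$ by a step of charge $q'$ at $y$. For bounded $t$ and a bounded charge $h=\chi*\nu$,*
$$J_x^t(\tilde\omega)-J_x^t(\omega)=t\,n\cdot gq'\;\Gamma(x,y)+O\big(\ell/d(x,y)\big),\tag{3.1}$$
$$\langle h,\tilde\omega-\omega\rangle=\int\Gamma(o,y)\,gq'\cdot\nu(do)+O\Big(\int\epsilon(o,y)\,|\nu|(do)\Big).\tag{3.2}$$

This is a deterministic consequence of (2.2). It is proved in the Appendix.

### 3.2 The moves and their densities

Let $q=v-tn$ be a basis vector. A *cluster* $I$ consists of $v_a$ particles of each species $a$. Give it the weight
$$w_x(I)=\prod_{z\in I}e^{-|z-x|^2/\Lambda^4}1_{|z-x|\le\ell},$$
and put
$$\Xi(\omega)=\sum_{I\subset\omega}w_x(I),\qquad M(\omega)=\int w_x(I)\,e^{H(\omega)-H(\omega+I)}\,dI .$$
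By (2.2), $\Xi$ is comparable to $\Lambda^{4\sum v_a}$ on regular configurations. We define two random moves.

- The move $T_x^+$ applies $\Phi_x^{-t}$. It then adds a cluster, distributed according to the normalized integrand of $M$.
- The move $T_x^-$ applies $\Phi_x^t$. It then deletes a cluster, chosen with probability $w_x(I)/\Xi$. It is undefined if $\Xi=0$.

Thus $T^\pm_x$ consists of steps at $x$ with total charge $\pm q$. Consider the measure $e^{-H}d\omega$ on configurations of all sizes. Its images under the two moves have the following densities with respect to it:
$$m_x^+(\omega)=\sum_{I\subset\omega}w_x(I)\frac{e^{-J_x^t(\omega-I)}}{M(\omega-I)},\qquad m_x^-(\omega)=\int w_x(I)\,e^{H(\omega)-H(\omega+I)}\frac{e^{-J_x^{-t}(\omega+I)}}{\Xi(\omega+I)}\,dI .$$
We need only know how these densities transform.

**Proposition 3.2.** *In the setting of Proposition 3.1,*
$$\log\frac{m_x^\pm(\tilde\omega)}{m_x^\pm(\omega)}=\pm\,q\cdot gq'\;\Gamma(x,y)+O(\epsilon(x,y)).\tag{3.3}$$

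Proof. Write $d=d(x,y)$. We first show that
$$\log\frac{M(\tilde\omega)}{M(\omega)}=-v\cdot gq'\;\Gamma(x,y)+O(\epsilon(x,y)).\tag{3.4}$$
Regard the integrand of $M$, without its indicator, as a function $f$ of one point of $I$. By (2.1), $\sup f\le C\int f$. By (2.1) and the bound $|\nabla V|\le C\Lambda\log N$, the Gaussian factor confines all but a fraction $N^{-2}$ of $\int f$ to $B(x,\ell/2)$. The edge of $B(x,\ell)$ can therefore be ignored.

Suppose the step is a flow $\Phi_y^s$, and substitute $I\mapsto\Phi_y^sI$. The Boltzmann factor and the Jacobian together multiply the integrand by $\exp(J_y^s(\omega)-J_y^s(\omega+I))$. This is evaluated by (3.1) with $x$ and $y$ interchanged. The points of $I$ move by $O(1/d)$, so $w_x$ changes by a factor $e^{O(\ell/d)}$. This gives (3.4).

Suppose the step adds a $b$-particle at $z'$. The integrand is multiplied by $\exp(-\sum_{z_i\in I}g_{a_ib}G(z_i,z'))$. If $|x-y|\ge10\ell$, (3.4) follows at once. Otherwise this factor is
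$$e^{-v\cdot gq'\,\Gamma(x,y)+O(1)}\prod_{z_i\in I}\big(|z_i-z'|/\ell\big)^{g_{a_ib}} .$$
The product is bounded. Since $\sup f\le C\int f$, it is at least $\ell^{-C}$ with probability at least $1/2$. This proves (3.4), deletion being the inverse step.

By (3.1) and (3.4), the fractions appearing in $m_x^+$ and $m_x^-$ equal, respectively,
$$e^{-J_x^t(\omega)}/M(\omega)\qquad\text{and}\qquad e^{-J_x^{-t}(\omega)},$$
up to factors $\ell^{O(1)}$ and factors independent of $\omega$ and $I$. This proves (3.3) when $|x-y|<10\ell$. It also shows that the edge of $B(x,\ell)$ can be ignored in $m_x^\pm$.

When $|x-y|\ge10\ell$, compare the sums and integrals term by term, matching $I$ with its image under the step. The factor $\Xi$ changes by $e^{O(\ell/d)}$, and all the other factors have been evaluated above. $\square$

The *dipole move* $T_\alpha$, for $\alpha=(x,y)$, is $T_y^-$ followed by $T_x^+$. When $T_y^-$ is undefined it leaves the configuration unchanged. It preserves the particle numbers.

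### 3.3 Recognizing an added charge

The case $q\cdot gq=2$, which includes the $(3,3,1)$ state, needs a cutoff. The cutoff prevents two equal charges from being added very close together.

Let $R_0^{1/2}\le r\le L$, $r_1=r/W$ and $r_0=r/W^2$. Let $\psi$ be the continuous function equal to $1$ on $(-\infty,0]$, equal to $0$ on $[1,\infty)$, and linear in between. With a small constant $c_0>0$ fixed below, put
$$A^\pm_r(x;\omega)=\psi\left(\log\frac{\operatorname{avg}_{z\in B(x,2r_0)}m_z^\pm(\omega)}{\operatorname{avg}_{z\in B(x,r_1)}m_z^\pm(\omega)}-c_0\log W\right).$$
Set $A_r^\pm=1$ if the logarithm is undefined, which happens only for irregular $\omega$.

For any positive density $f$, any $\delta\le\rho$, and any cap $B$ of radius at least $\rho$,
$$\operatorname*{avg}_{x\in B}\frac{f(B(x,\delta))}{f(B(x,\rho))}\le C\frac{\delta^2}{\rho^2}.\tag{3.5}$$
To see this, assume $\delta\le\rho/2$. The integral over $B$ is at most $\pi\delta^2\int f(dz)/f(B(z,\rho/2))$, taken over the $\delta$-neighbourhood of $B$. Each cap of radius $\rho/4$ contributes at most one to the last integral.

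**Proposition 3.3.** *Let $B$ be a cap of radius at least $r_1$.*

*(i) For regular $\omega$, the average of $1-A_r^\pm(x;\omega)$ over $x\in B$ is at most $CW^{-c_0}$.*

*(ii) There are events $\mathcal E^\pm(x')$, whose probabilities average to at most $CW^{-c_0}$ over $x'\in B$, with the following property. Let $\omega\notin\mathcal E^\pm(x')$ be regular. Let $\tilde\omega$ come from $\omega$ by a dipole move of length at least $r$ which places the charge $\pm q$ at $x'$. Then $A_r^\pm(x;\tilde\omega)=0$ for all $x\in B(x',r_0)$.*

Proof. Part (i) follows from (3.5) and Markov's inequality.

For (ii), let $\mathcal E^\pm(x')$ be the event that the stated property fails. We may suppose that $B$ has radius $r_1$. In the equal-area chart centred on $B$, take the concentric square $Q_0$ of side $10r_1$. Divide it repeatedly into $b^2$ equal squares, where $b$ is a large constant. Stop at the first generation $k$ with side at most $r_0/2$, so that $b^k$ is comparable to $W$. Let $Q_j$ be the square of generation $j$ containing $x'$.

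Choose $x'$ uniformly in $Q_0$, independently of $\omega$, and let $\omega^*$ be the result of $T_{x'}^\pm$. Put $f(z)=m_z^\pm(\omega)$, $f^*(z)=m_z^\pm(\omega^*)$ and $\gamma=q\cdot gq$. For regular $\omega$, (3.3) gives
$$f^*(z)=\text{const}\cdot f(z)\,d(z,x')^{-\gamma}e^{O(\epsilon(z,x'))}.\tag{3.6}$$
By the definition of $m^\pm$, the conditional density of $x'$ given $\omega^*$ is proportional to $f^*$ on $Q_0$.

Put $u_j=\operatorname{avg}_{Q_j}f^*/\operatorname{avg}_{Q_{j-1}}f^*$. Call generation $j$ *flat* if the corresponding ratio lies in $[1/2,2]$ for all $b^2$ children of $Q_{j-1}$. Given $\omega^*$ and $Q_{j-1}$, the mean of $u_j^{-1/2}$ is the average of the square roots of these ratios. This is at most $1$, and at most $1-c$ if the generation is not flat. Consequently
$$\mathbb P\Big(\prod_j u_j\le W^{2c_0},\text{ and at least $k/2$ generations are not flat}\Big)\le W^{c_0}(1-c)^{k/2}.$$

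Suppose generation $j$ is flat and its squares have side $s$. By (3.6), up to a common factor, the $f$-mass of $Q_j$ is at most $Cs^\gamma$. A sibling at distance at least $C's$ has $f$-mass at least $c(C's)^\gamma$. So at most $C''$ children have $f$-mass not exceeding that of $Q_j$, where $C''$ is independent of $b$.

Given $\omega$, the point $x'$ is uniform. At each generation the last property therefore has conditional probability at most $C''/b^2$. Taking $b^2\ge16C''$, the probability that $\omega$ is regular and at least $k/2$ generations are flat is at most $2^k(C''/b^2)^{k/2}\le2^{-k}$.

For small $c_0$ it follows that $\prod u_j>W^{2c_0}$ outside an event of probability $CW^{-c_0}$. The other end of the dipole is far from $Q_0$. So on $Q_0$, (3.3) shows that $m_z^\pm(\tilde\omega)$ is a constant multiple of $f^*(z)\ell^{O(1)}$, for every possible $\tilde\omega$.

If $x'\in B$ and $|x-x'|\le r_0$, then $B(x,2r_0)\supset Q_k$ and $B(x,r_1)\subset Q_0$. The ratio defining $A_r^\pm(x;\tilde\omega)$ is thus at least $\ell^{-C}W^{2c_0}\ge eW^{c_0}$, and the cutoff vanishes. $\square$

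## 4 A lower bound on charge fluctuations

### 4.1 Polarizing with dipoles of one length

A *block* consists of the following data:

- a basis vector $q$ and a point $o\in S$;
- lengths $R\in[R_0,L/10]$ and $r\in[R^{7/8},R^{15/16}]$;
- a function $u$, constant outside $B(o,2R)$, with $|\nabla^ju|\le CR^{-j}$ for $j=1,2,3$.

Its charge is $h_u=-q\,\Delta u/2\pi$.

Let $p_r(x,y)=1_{r\le|x-y|\le2r}/(3\pi r^2)$, and let $\sigma_r^2$ be the mean square geodesic length of a jump with this law. For $\alpha=(x,y)$ write $d\alpha=p_r(x,y)\,dx\,dy$, and put
$$s(d\alpha)=\frac{u(x)-u(y)}{\pi\sigma_r^2}\,d\alpha,\qquad\bar s(d\alpha)=\frac{1_{x,y\in B(o,3R)}}{rR}\,d\alpha .$$
Then $|s|\le C\bar s$, and $\bar s$ has mass at most $CR/r\le Cr^{1/7}$. Taylor's formula gives
$$\int(\delta_x-\delta_y)\,s(d\alpha)=-\frac{\Delta u}{2\pi}+O(r/R^3)\,1_{B(o,3R)} .\tag{4.1}$$

Let $\varrho_\alpha$ be the density, with respect to $\mathbb P$, of the image of $\mathbb P$ under $T_\alpha$. It is the product of $m_x^+(\omega)$ and an average of $m_y^-$ over preimages of $\omega$ under $T_x^+$. So for regular $\omega$, (3.3) gives
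$$\varrho_\alpha=m_x^+m_y^-\exp\big(q\cdot gq\;\Gamma(x,y)+O(\epsilon(x,y))\big).$$

Use primes for a second block, and let $\tilde\omega$ be the result of applying $T_\alpha$ to a regular $\omega$. Then
$$\varrho_{\alpha'}(\tilde\omega)=\varrho_{\alpha'}(\omega)\,e^{\mathcal I+O(\epsilon_{\alpha\alpha'})},\qquad\mathcal I=\theta\log\frac{d(x,y')\,d(y,x')}{d(x,x')\,d(y,y')},\qquad\theta=q\cdot gq' .\tag{4.2}$$
Here $\epsilon_{\alpha\alpha'}$ is the sum of $\epsilon(x',y')$ and the values of $\epsilon$ at the four pairs occurring in $\mathcal I$. By Cauchy–Schwarz, either $|\theta|<2$, or else $\theta=2$ and $q=q'$.

Put $A_\alpha=A_r^+(x)A_r^-(y)$. The image of $A_\alpha\mathbb P$ under $T_\alpha$ has density $\varrho_\alpha\bar A_\alpha$, where $\bar A_\alpha(\omega)$ is an average of $A_\alpha$ over preimages of $\omega$.

Choose sets $\mathcal R_0\subset\dots\subset\mathcal R_3$ of regular configurations, with increasing constants. We require that $\mathbb P(\mathcal R_0^c)\le e^{-\Lambda/2}$, and that dipole moves and their inverses take $\mathcal R_k$ into $\mathcal R_{k+1}$. Then $\mathbb E[1+\varrho_\alpha;\mathcal R_1^c]\le2e^{-\Lambda/2}$. The variable attached to the block is
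$$\mathcal D=1_{\mathcal R_2}\int(\varrho_\alpha\bar A_\alpha-A_\alpha)\,s(d\alpha).$$
If $|\Psi|\le N^C$, or if $\Psi=\mathcal D'$, it satisfies
$$\mathbb E[\mathcal D\Psi]=\int\mathbb E\big[A_\alpha(\omega)\big(\Psi(\tilde\omega)-\Psi(\omega)\big);\,\omega\in\mathcal R_1\big]\,s(d\alpha)+O(N^{-1}).\tag{4.3}$$
Indeed, the identity is exact without the restrictions to $\mathcal R_1$ and $\mathcal R_2$. For $|\Psi|\le N^C$ these restrictions cost $N^Ce^{-\Lambda/2}$. For $\Psi=\mathcal D'$ the indicator of $\mathcal R_2$ is already present. The integrand then vanishes off $\mathcal R_3$, and on $\mathcal R_3$ it is at most $N^C(1+\int\varrho_{\alpha'}\,d\bar s')$ by (4.2). So the cost is the same.

### 4.2 Covariances of the blocks

We call a quantity *negligible* if it is $O(\Lambda^{-2})$.

**Proposition 4.1.** *For a bounded charge $h$, a regular $\omega$, and any outcomes $\tilde\omega$ of the moves $T_\alpha$,*
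$$\int A_\alpha(\omega)\langle h,\tilde\omega-\omega\rangle\,s(d\alpha)=\langle h,h_u\rangle+O(\Lambda^{-2}).\tag{4.4}$$
*For two blocks with $r\le r'$,*
$$\mathbb E[\mathcal D\mathcal D']=\langle h_u,h_{u'}\rangle+O\left(\lambda^2\Big(\frac r{r'}\Big)^{1/2}\min\Big(\frac R{R'},\frac{R'}R\Big)+\Lambda^{-2}\right).\tag{4.5}$$

Proof. For (4.4) apply (3.2). Its error term contributes $O(\ell^2/r)$. Next,
$$|\Gamma(z,x)-\Gamma(z,y)|\le\frac{Cr\log N}{r+|x-z|}.$$
This majorant varies by a bounded factor on caps of radius $r$, and its $\bar s$-integral is $O(\log N)$. By Proposition 3.3(i), replacing $A_\alpha$ by $1$ therefore costs $O(W^{-c_0}\log N)$. Now use (4.1) and $|\Gamma-G|\le\ell/|x-y|$.

For (4.5) we record two estimates. First, let $k(\alpha,\alpha')\ge0$ be rotation invariant. After integration over $y$ and $y'$ it depends only on $|x-x'|$, and so
$$\iint k\,d\bar s\,d\bar s'\le\frac C{rr'}\min\Big(\frac R{R'},\frac{R'}R\Big)\sup_{\alpha'}\int k\,d\alpha .\tag{4.6}$$

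Second, let $\delta$ be the least distance from an end of $\alpha$ to an end of $\alpha'$, and put
$$\Theta=\frac{rr'}{(r+|x-x'|)(r+|x-y'|)} .$$
By the triangle inequality, the cross ratio in (4.2) is at most
$$\Big(1+\frac{2r}{d(x,x')}\Big)\Big(1+\frac{2r}{d(y,y')}\Big).\tag{4.7}$$
Its reciprocal obeys the same bound with $x'$ and $y'$ interchanged. Together with the mean value theorem, this gives $|\mathcal I|\le C\Theta\log N$ always, and $|\mathcal I|\le C\Theta\le C$ when $\delta\ge r$. Also
$$\int\Theta\,d\alpha\le Crr'\log N,\qquad\int\Theta^2d\alpha\le Cr^2\log(2r'/r).$$

Now take $\Psi=\mathcal D'$ in (4.3). Write $\varrho=\varrho_{\alpha'}(\omega)$ and $\kappa=\varrho_{\alpha'}(\tilde\omega)/\varrho$. The expression to be averaged, and integrated against $s\otimes s'$, is the sum of
$$\begin{aligned}
E_0&=\varrho\,\mathcal I,\\
E_1&=\varrho\,A_\alpha\bar A_{\alpha'}(\tilde\omega)\,(\kappa-1-\mathcal I),\\
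E_2&=\varrho\,\big(A_\alpha\bar A_{\alpha'}(\omega)-1\big)\,\mathcal I,\\
E_3&=\varrho\,A_\alpha(1+\mathcal I)\big(\bar A_{\alpha'}(\tilde\omega)-\bar A_{\alpha'}(\omega)\big)-A_\alpha\big(A_{\alpha'}(\tilde\omega)-A_{\alpha'}(\omega)\big),
\end{aligned}$$
where $A_\alpha$ is evaluated at $\omega$. Since $\mathbb E\varrho=1$, the term $E_0$ gives $\langle h_u,h_{u'}\rangle$ up to a negligible error, by (4.1).

*The term $E_1$.* When $\delta\ge r$ we have $|\kappa-1-\mathcal I|\le C(\Theta^2+\epsilon_{\alpha\alpha'})$. By (4.6), the contribution of $\Theta^2$ is within the error in (4.5). The mean of $\epsilon_{\alpha\alpha'}$ over the second block is $O(\ell^2/r')$, and $\bar s\otimes\bar s'$ has mass $O(r'^{2/7})$. So the contribution of $\epsilon_{\alpha\alpha'}$ is negligible.

When $\delta<r$ we use
$$|\kappa-1-\mathcal I|\le C\Big(1+\frac{\ell^C}{\ell+\delta}\Big)e^{\mathcal I}+1+|\mathcal I| .\tag{4.8}$$
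For fixed $\alpha'$, the points $x,y$ range over caps of radius $3r$, and $d\alpha\le r^{-2}dx\,dy$.

If $|\theta|<2$, then (4.7) shows that (4.8) integrates to $O(r^2+\ell^Cr^{|\theta|})=O(r^2)$.

If $\theta=2$, first exclude the *collisions* $|x-x'|\le r_0$ and $|y-y'|\le r_0$. The integral is then $O(r^2\log^2W+\ell^CW^8)=O(r^2\lambda^2)$. In both cases (4.6) gives a contribution within the error in (4.5).

Over the collisions, (4.8) integrates to at most $\ell^Cr^2$. But $\mathbb E[\varrho A_\alpha]$ is the expectation of $A_\alpha$ after the move $T_{\alpha'}$. For $|x-x'|\le r_0$, Proposition 3.3(ii) bounds it by $\mathbb P(\mathcal E^+(x'))+e^{-\Lambda/2}$. The relevant $x'$ lie in a cap of radius $4\min(R,R')$. These collisions therefore contribute $O(\ell^CW^{-c_0})$, which is negligible. The collisions at $y'$ are treated in the same way.

*The term $E_2$.* We have
$$\mathbb E|E_2|\le C\Theta\log N\;\mathbb E\big[\varrho(1-A_\alpha)+(1-A_{\alpha'})\big].$$
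For the first summand, fix $\omega$ and $\alpha'$ and apply Proposition 3.3(i) on caps of radius $r$, on which $\Theta$ varies by a bounded factor. With (4.6) this gives $O(\Lambda W^{-c_0})$.

For the second summand, the kernel obtained by integrating $\Theta$ over $y,y'$ has norm $O(rr'\log N)$ on $L^2(S)$. The function $(1-A_{r'}^\pm)1_{B(o',3R')}$ has $L^2$ norm $O(R'W^{-c_0/2})$. The contribution is thus $O(\Lambda W^{-c_0/2})$. Both contributions are negligible.

*The term $E_3$.* Let $\omega_1$ and $\omega_2$ be preimages of $\omega$ and $\tilde\omega$ under $T_{\alpha'}$. They are joined by steps whose charges at $x'$ and $y'$ cancel. By (3.3), the densities $m_z^\pm$ belonging to $q'$ change between them by the factor $e^{\xi_1(z)+\xi_2(z)}$, where
$$\xi_1=\pm\theta\big(\Gamma(z,x)-\Gamma(z,y)\big)+O\big(\epsilon(z,x)+\epsilon(z,y)\big),\qquad\xi_2=O\big(\epsilon(z,x')+\epsilon(z,y')\big).$$
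The same is true between $\omega$ and $\tilde\omega$. Let $\Omega(\omega)$ be the largest change that such factors can produce in $A_{\alpha'}(\omega)$. Then $\mathbb E|E_3|\le C\log N\;\mathbb E\,\Omega$. It suffices to show that, for each regular $\omega$,
$$\iint\Omega\,d\bar s\,d\bar s'\le\ell^C/W .$$

By symmetry we consider only the factor $A_{r'}^+(x')$. Put $\rho=r'/W$. Let $\pi$ run over the two probability measures proportional to $m_z^+dz$ on the caps about $x'$ which define this factor. For any constant $\xi_0$, the change is at most
$$\min\left(1,\ \ell^C\sum_\pi\int\Big(|e^{\xi_1(z)-\xi_0}-1|+\frac1{d(z,x')}\Big)\pi(dz)\right).$$
By (3.5), summed over dyadic radii, $\int\pi(dz)/d(z,x')$ has mean $O(W^2/r')$ over $x'$. It contributes at most $\ell^CW^2r'^{-5/7}$. For the remaining part there are three cases.

(a) Both ends of $\alpha$ lie outside $B(x',2\rho)$. Take $\xi_0=\theta(\Gamma(x',x)-\Gamma(x',y))$. Then
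$$|e^{\xi_1-\xi_0}-1|\le\frac{C\rho r}{|x-x'|\,|y-x'|}+\frac{C\ell^2}\rho .$$
The first term has $d\alpha$-integral $O(\rho r\log N)$, so (4.6) gives the required bound. The second again contributes at most $\ell^CW^2r'^{-5/7}$.

(b) An end of $\alpha$ lies in $B(x',2\rho)$, and $r\ge\rho$. These $\alpha$ have measure $O(\rho^2)=O(\rho r)$. We bound the change by $1$ and use (4.6).

(c) An end of $\alpha$ lies in $B(x',2\rho)$, and $r<\rho$. Take $\xi_0=0$. Since $|\theta|\le2$,
$$|e^{\xi_1(z)}-1|\le\ell^C\sum_{w\in\{x,y\}}\Big(\frac r{d(z,w)}+\frac{r^2}{d(z,w)^2}\Big).$$
Uniformly in $z$, the $\bar s$-integral over these $\alpha$ is at most $\ell^C\min(1,\rho/R)$. The relevant $\alpha'$ have $\bar s'$-measure at most $C\min(R+\rho,R')^2/(r'R')$. The product is at most $\ell^C\rho/r'=\ell^C/W$, whether $R\ge\rho$ or $R<\rho$. $\square$

### 4.3 Averaging over the lengths

**Proposition 4.2.** *For bounded charges $\mu$ and $h$,*
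$$\operatorname{Var}_\mu\langle h,\omega\rangle\ge\langle h,h\rangle-C\lambda^3 .$$

Proof. Expand $h=\sum_qq\int\chi_o\,\nu_q(do)$ in our basis. For each $R=2^kR_0\le L/10$ use the function $u=G(\chi_o^R-\chi_o^{2R})$. It is constant outside $B(o,2R)$, being harmonic there and rotation invariant about $o$.

Let $\mathcal D_{q,o,R}$ be the average of the block variables over the powers of two $r\in[R^{7/8},R^{15/16}]$. There are at least $c\log R$ of these. Put
$$\mathcal D=\sum_q\int\sum_R\mathcal D_{q,o,R}\,\nu_q(do).$$
The charges of the blocks telescope to
$$h_0=\sum_qq\int(\chi_o^{R_0}-\chi_o^{R_*})\,\nu_q(do),$$
where $R_*$ is comparable to $L$. Hence $\langle h-h_0,h-h_0\rangle\le C\log R_0\le C\lambda$.

Let $X=\langle h,\omega\rangle-\mathbb E\langle h,\omega\rangle$. There are $O(\log N)$ values of $R$, so the negligible errors add up to $o(1)$. By (4.3) and (4.4), $\mathbb E[X\mathcal D]=\langle h,h_0\rangle+o(1)$. By (4.5),
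$$\mathbb E\mathcal D^2-\langle h_0,h_0\rangle\le C\lambda^2\sum_{R,R'}\frac{\min(R/R',R'/R)}{\log R}+o(1)\le C\lambda^3 .$$
Therefore
$$\mathbb EX^2\ge2\,\mathbb E[X\mathcal D]-\mathbb E\mathcal D^2\ge\langle h,h\rangle-\langle h-h_0,h-h_0\rangle-C\lambda^3.\qquad\square$$

Proof of Theorem 1.1. The second derivative of $F$ at $\mu$ in the direction $h$ is $\operatorname{Var}_\mu\langle h,\omega\rangle-\langle h,h\rangle$. So Proposition 4.2 gives
$$F(\mu+h)\ge F(\mu)-\mathbb E_\mu\langle h,\omega+\mu\rangle-C\lambda^3 .\tag{4.9}$$
At $\mu=0$ the expectation vanishes by rotation invariance. Thus $F\ge-C\lambda^3$.

Let $k$ be a bounded integer of either sign. Iterating Proposition 2.2 gives
$$F(ke_a\chi_o)=\log\frac{Z_{\mathbf N+ke_a}(0)}{Z_{\mathbf N}(0)}+O(\lambda).$$
The logarithm is therefore at least $-C\lambda^3$. Now apply this conclusion to the system with particle numbers $\mathbf N+ke_a$, with $-k$ in place of $k$. It shows that the same logarithm is at most $C\lambda^3$. Hence $F(ke_a\chi_o)=O(\lambda^3)$.

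For a sufficiently large fixed $k$, a bounded charge $\mu$ is the barycentre of a probability measure on the charges $0$ and $\pm ke_a\chi_o$. Average (4.9) with $\mu+h$ distributed according to this measure. The term linear in $h$ disappears, leaving $F(\mu)\le C\lambda^3$.

Finally, (4.9) applied to $h$ and to $-h$ gives the second assertion. $\square$

## 5 Properties of the screening phase

We continue to assume (1.2) and (1.3). From now on $\mathbb E$ refers to (1.1).

### 5.1 Quasi-holes

Fix $t_1,\dots,t_k\in[0,\infty)^p$ and put $t=\sum_jt_j$. For points $\eta_j$ at mutual distances at least one, let
$$Q=\prod_{j=1}^k\prod_i|z_i-\eta_j|^{t_{j,a_i}},$$
and let $\mathbb P^Q$ be the law (1.1) reweighted by $Q$.

Suppose $2\le R_1\le R_2/2\le L/20$, and put $\tau=\log(R_2/R_1)$. The excess number of $b$-particles around $\eta_1$, averaged over radii, is
$$\mathcal N_b=\frac1\tau\int_{R_1}^{R_2}\Big((\chi*\omega_b)(B(\eta_1,R))-n_b\pi R^2\Big)\frac{dR}R .$$

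**Proposition 5.1.** *Uniformly in the positions,*
$$\log\mathbb EQ=c_N\big(t\cdot\mathbf N+\tfrac12t\cdot g^{-1}t\big)-\sum_{j<l}t_j\cdot g^{-1}t_l\,\log|\eta_j-\eta_l|+O(\lambda^3).\tag{5.1}$$
*If $\eta_2,\dots,\eta_k$ lie outside $B(\eta_1,2R_2)$, then for $0<\delta\le1$,*
$$\mathbb P^Q\big(|\mathcal N_b+(g^{-1}t_1)_b|>\delta\big)\le\exp(C\lambda^3-c\delta^2\tau).\tag{5.2}$$

Proof. Let $\mu=\sum_jg^{-1}t_j\,\chi_{\eta_j}$. Then
$$Q=\exp\big(c_N\,t\cdot\mathbf N-\langle\mu,\omega\rangle-\zeta\big),\qquad\zeta=\sum_{j,a}t_{j,a}(G\omega_a-Y_a)(\eta_j).$$
By (2.1), $\zeta\ge-C$.

Theorem 1.1 gives $\mathbb E_\mu Y_a=-\chi*G\mu_a+O(\lambda^3)$. Applying $\Delta\chi*$ shows that $\chi*\chi*\mathbb E_\mu\omega_a=O(\lambda^3)$. By (2.1), the one-point densities under $\mathbb P_\mu$ are then $O(\lambda^3)$, and so $\mathbb E_\mu\zeta\le C\lambda^3$. Jensen's inequality yields
$$e^{-C\lambda^3}\le\mathbb E_\mu e^{-\zeta}\le C .$$
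Now (5.1) follows from $F(\mu)=O(\lambda^3)$ on evaluating $\langle\mu,\mu\rangle$. We also obtain $\mathbb P^Q\le e^{C\lambda^3}\mathbb P_\mu$.

Let $u=\int_{R_1}^{R_2}1_{B(\eta_1,R)}\,dR/R$. Its Laplacian has bounded total variation, so $h=-g^{-1}e_b\,\chi*\Delta u/2\pi$ is a bounded charge. We have $\langle h,h\rangle\le C\tau$ and
$$\langle h,\omega+\mu\rangle=\tau\big(\mathcal N_b+(g^{-1}t_1)_b\big)+O(1).$$
For $|s|\le1$,
$$\log\mathbb E_\mu e^{s\langle h,\omega+\mu\rangle}=F(\mu-sh)-F(\mu)+\tfrac12s^2\langle h,h\rangle\le C\lambda^3+Cs^2\tau .$$
Markov's inequality with $s=\pm c\delta$ gives (5.2). $\square$

For a Halperin state $g=2K$, and a quasi-hole of type $a$ has $t_j=2e_a$. So as soon as $\tau/\lambda^3\to\infty$, the excess number $\mathcal N_b$ tends in probability to $-(K^{-1})_{ab}$. In the $(3,3,1)$ state a quasi-hole therefore expels $3/8$ of a particle from its own layer and attracts $1/8$ in the other, for a total charge $1/4$.

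### 5.2 Sum rules and fluctuations

The field $Y_a$ is, up to sign and a constant, the smoothed logarithm of $\prod_{i:a_i=a}|z-z_i|$.

**Proposition 5.2.** *Uniformly in $x,y\in S$,*
$$\operatorname{Cov}\big(Y_a(x),Y_b(y)\big)=(g^{-1})_{ab}\log\frac L{1+|x-y|}+o(\log N).\tag{5.3}$$
*Moreover $Y(x)/\sqrt{\log L}$ converges in law to a centred Gaussian vector with covariance $g^{-1}$.*

Proof. The second assertion of Theorem 1.1 gives $|F(sh)|\le C|s|\lambda^3$ for $|s|\le1$. Hence for fixed real $s$,
$$\log\mathbb E\exp\frac{s\langle h,\omega\rangle}{\sqrt{\log L}}=\frac{s^2\langle h,h\rangle}{2\log L}+o(1),$$
uniformly over bounded charges $h$. Since $\langle h,h\rangle=O(\log L)$, this gives Gaussian limits, with convergence of moments, along any sequence on which $\langle h,h\rangle/\log L$ converges. In particular $\operatorname{Var}\langle h,\omega\rangle=\langle h,h\rangle+o(\log N)$ uniformly. Apply this to linear combinations of the charges $g^{-1}e_a\chi_x$. $\square$

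Let $f\in C_c^\infty(\mathbb R^2;\mathbb R^p)$. In normal coordinates about a point of $S$, put $f_R(z)=f(z/R)$ and
$$X_R=\sum_a\int f_{R,a}\,d\hat\omega_a,\qquad\sigma_f^2=\frac1{2\pi}\sum_{a,b}(g^{-1})_{ab}\int\nabla f_a\cdot\nabla f_b .$$
The statement $\operatorname{Var}X_R\to\sigma_f^2$ is the weak form of the matrix Stillinger–Lovett sum rule
$$\int|x|^2\rho^T_{ab}(x,0)\,dx=-\frac2\pi(g^{-1})_{ab},$$
where $\rho^T_{ab}$ is the truncated two-point correlation.

**Proposition 5.3.** *Fix $0<\delta<1/4$. Uniformly for $N^\delta\le R\le N^{1/2-\delta}$ we have $\operatorname{Var}X_R\ge\sigma_f^2-o(1)$. Furthermore,*
$$\int_\delta^{1/2-\delta}\big|\operatorname{Var}X_{N^s}-\sigma_f^2\big|\,ds\longrightarrow0 .\tag{5.4}$$
*Along any sequence of such $R$ with $\operatorname{Var}X_R\to\sigma_f^2$, the variable $X_R$ converges in law to a centred Gaussian of variance $\sigma_f^2$.*

Proof. Let $h=-g^{-1}\chi*\Delta f_R/2\pi$ and $X=\langle h,\omega\rangle$. By (2.2) and Proposition 2.1, $X-X_R\to0$ in $L^2$. Also $\langle h,h\rangle\to\sigma_f^2$.

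We may assume that $f$ is supported in the unit disc. Expand $g^{-1}f_R=\sum_qq\,u_q$. Let $\mathcal D$ be the sum over $q$ of the block variables of $u_q$, averaged over $r$ as before. Proposition 4.1 gives
$$\mathbb E[X\mathcal D]=\sigma_f^2+o(1),\qquad\mathbb E\mathcal D^2=\sigma_f^2+O(\lambda^2/\log R)+o(1).$$
Hence
$$\mathbb E(X-\mathcal D)^2=\operatorname{Var}X-\sigma_f^2+o(1),\tag{5.5}$$
which proves the lower bound.

Each move changes $X$ by $O(r/R)$, and $\bar s$ has mass $O(R/r)$. So (4.3), (4.4) and Taylor's formula give
$$\mathbb E[\mathcal De^{itX}]=it\sigma_f^2\,\mathbb Ee^{itX}+o(1),$$
locally uniformly in $t$. When (5.5) tends to zero we may replace $\mathcal D$ by $X$. The resulting differential equation identifies the Gaussian characteristic function.

It remains to prove (5.4). Put $w_{R,a}=-\Delta f_{R,a}/2\pi$, so that $X=\sum_a\int w_{R,a}Y_a$. By (5.3) and rotation invariance,
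$$\operatorname{Var}X-\langle h,h\rangle=\sum_{a,b}\iint w_{R,a}(x)\,w_{R,b}(y)\,E_{ab}(|x-y|)\,dx\,dy,\qquad\sup|E_{ab}|=o(\log N).$$
Let $P_{ab}$ be the radial average of the planar cross-correlation of $\Delta f_a/2\pi$ and $\Delta f_b/2\pi$. It is bounded, has compact support, and has integral zero over $\mathbb R^2$. Up to an error $O(R\log N/L)$, each double integral equals
$$\int_{\mathbb R^2}R^{-2}P_{ab}(|z|/R)\,E_{ab}(|z|)\,dz .$$
The function $\tilde P(s)=s^{-2}\int_0^sP_{ab}(v)\,v\,dv$ is bounded and has compact support. For any $R_1<R_2$,
$$\int_{R_1}^{R_2}R^{-2}P_{ab}(|z|/R)\frac{dR}R=R_1^{-2}\tilde P(|z|/R_1)-R_2^{-2}\tilde P(|z|/R_2),$$
and the right side has bounded $L^1$ norm. Consequently
$$\int_{N^\delta}^{N^{1/2-\delta}}\big(\operatorname{Var}X_R-\sigma_f^2\big)\frac{dR}R=o(\log N).$$
The integrand is bounded below by $-o(1)$, so (5.4) follows. $\square$

## Appendix

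Proof of Proposition 3.1. Write $D=d(x,y)$, $d_x=d(x,\cdot)$, $d_y=d(y,\cdot)$ and $d_*=\min(d_x,d_y)$. Then $d_xd_y\ge Dd_*/2$. The symbol $O^*$ allows a fixed power of $\log N$, independent of $\ell$, so that $O^*(1/D)=O(\ell/D)$. Replacing $N_a/N$ by $n_a$ causes errors of this size. Note also that $G\chi_x^\ell=\Gamma(x,\cdot)+O(\ell/d_x)$.

A *bump* of width $R$ and height $h$ is a Lipschitz function $b$, supported in a cap of radius $R$, with $|b|+R|\nabla b|\le h$. We regard vector fields as $\mathbb R^3$-valued functions. A dyadic partition of unity writes $\varphi_x$ as a sum of $O(\log N)$ bumps centred at $x$, of widths $R\ge\ell$ and heights $C/R$.

Write $[b]=b(z)-b(z')$ and $[z]=z-z'$, and put
$$k_b(z,z')=-\frac{[b]\cdot[z]}{|[z]|^2}.$$
For a tangent field $b$, this is the derivative of $G(z,z')$ when both points move along $b$. Integration by parts gives $\int k_{\varphi_x}(z,z')\,dz'=G\chi_x^\ell(z)$.

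For a bump centred at $x$ we have $|k_b|\le Ch/R$ and
$$|\nabla_{z'}k_b|\le C\Big(\frac{|\nabla b(z')|}{|[z]|}+\frac{|[b]|}{|[z]|^2}\Big).$$
So the oscillation integral in (2.2) for $k_b(z,\cdot)$ is at most $ChR\log N/(R+|z-x|)$. Summing over the bumps of $\varphi_x$ gives
$$\int k_{\varphi_x}(z,z')\,d\hat\omega_a(z')=O^*\big(1/d_x(z)\big).\tag{A.1}$$

We have $J_x^t(\omega)=\int_0^tP(\Phi_x^s\omega)\,ds$, where
$$P(\omega)=\sum_{i<j}g_{a_ia_j}k_{\varphi_x}(z_i,z_j)+\sum_i(\varphi_x\cdot\nabla U_{a_i}-\operatorname{div}\varphi_x)(z_i).$$
By (A.1), adding an $a$-particle at $z$ changes $P$ by $(gn)_aG\chi_x^\ell(z)+O^*(1/d_x(z))$. The flow moves points by at most one and preserves regularity. This proves (3.1) for a particle step.

For a flow step, note that $\Phi_x^s\Phi_y^u=\Psi^u\Phi_x^s$, where $\Psi^u$ is the flow of the push-forward $\xi=(\Phi_x^s)_*\varphi_y$. It therefore suffices to show that, at regular configurations,
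$$\partial_\xi P=n\cdot gn\;\Gamma(x,y)+O(\ell/D).\tag{A.2}$$
Put $\zeta=\xi-\varphi_y$ and $\eta=(\xi\cdot\nabla)\varphi_x$. The field $\zeta$ is an integral of push-forwards of the Lie bracket of $\varphi_x$ and $\varphi_y$. The derivative bounds on these two fields give
$$|\nabla^j\zeta|+|\nabla^j\eta|\le\frac C{D\,d_*^{2+j}}\qquad(j=0,1).$$
So $\zeta$ and $\eta$ are sums of $O(\log N)$ bumps of widths $R\ge\ell$ and heights $C/(DR^2)$.

The one-body part of $\partial_\xi P$ is $O^*(1/D)$. This follows from these bounds, together with $|\xi||\varphi_x|\le C/D$, the bound $\sum_i|\nabla^2U(z_i)|=O^*(1)$, and the bound $O(\Lambda)$ on the number of particles in a unit cap.

The two-body part is $\frac12\sum g_{ab}\iint\mathcal K\,d\omega_a\,d\omega_b$, where $\mathcal K$ vanishes on the diagonal and otherwise
$$\mathcal K=k_\eta-\frac{[\varphi_x]\cdot[\xi]}{|[z]|^2}+\frac{2([\varphi_x]\cdot[z])([\xi]\cdot[z])}{|[z]|^4}.$$
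Integration by parts gives
$$\int\mathcal K(z,z')\,dz'=\xi\cdot\nabla G\chi_x^\ell(z)-\int k_{\varphi_x}(z,z')\operatorname{div}\xi(z')\,dz' .\tag{A.3}$$
Substitute $\omega_a=(N_a/N)\,dz+\hat\omega_a$. The integral of (A.3) against $dz$ is
$$2\int\xi\cdot\nabla G\chi_x^\ell=2\Gamma(x,y)+O(\ell/D),$$
which gives the main term of (A.2).

The integral of (A.3) against $\hat\omega_a$ is $O^*(1/D)$. For its first term use (2.2), the gradient being at most $C/(Dd_*^2)$. For its second use (A.1) and $\int|\operatorname{div}\xi|/d_x\le C/D$.

There remains $\iint\mathcal K\,d\hat\omega_a\,d\hat\omega_b$. Applying (2.2) in each variable bounds this by $C\Lambda^2$ times the double integral of the largest mixed second difference of $\mathcal K$ on $B(z,1)\times B(z',1)$. We estimate that difference by the mixed derivative when $|[z]|\ge3$, and by the supremum otherwise.

For a bump $b$ of $\eta$, the mixed difference of $k_b$ is at most $ChR^{-1}(1+|[z]|)^{-2}$. It vanishes unless one variable is within unit distance of the support. Its integral is $O(hR\log N)=O^*(1/D)$.

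The other two terms of $\mathcal K$ are bilinear in $\varphi_x$ and $\xi$. For a pair of bumps with widths $R_1\le R_2$ and heights $h_1,h_2$, the mixed difference is at most
$$\frac{Ch_1h_2}{R_1R_2(1+|[z]|)^2},$$
and one variable must be near the smaller support. Its integral is $O(h_1h_2\log N)$. This is $O^*(1/D)$ unless the two bumps come from $\varphi_x$ and $\varphi_y$ and both have width less than $D/10$. In that case one variable must be near each support, so $|[z]|\ge cD$. The integral is then at most $Ch_1h_2R_1R_2/D^2\le C/D^2$. This proves (A.2), and with it (3.1).

Finally, (3.2) is immediate for a particle step. For a flow step it suffices to differentiate $\int G\chi_o\,d\omega_b$ along $\varphi_y$. By (2.2) the derivative is
$$\int\varphi_y\cdot\nabla G\chi_o\,d\omega_b=n_b\int\chi_y^\ell\,G\chi_o+O^*\big(1/d(o,y)\big)=n_b\Gamma(o,y)+O\big(\ell/d(o,y)\big).\qquad\square$$

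## References

[AJ21] J. Aru and J. Junnila, *Reconstructing the base field from imaginary multiplicative chaos*, Bull. London Math. Soc. 53 (2021), 861–870.

[AR20] Y. Ameur and J. L. Romero, *The planar low temperature Coulomb gas: separation and equidistribution*, arXiv:2010.10179.

[BBNY19] R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau, *The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem*, Adv. Theor. Math. Phys. 23 (2019).

[Be17] N. Berestycki, *An elementary approach to Gaussian multiplicative chaos*, Electron. Commun. Probab. 22 (2017).

[BF80] D. Brydges and P. Federbush, *Debye screening*, Commun. Math. Phys. 73 (1980), 197–246.

[BGN11] P. Bonderson, V. Gurarie and C. Nayak, *Plasma analogy and non-Abelian statistics for Ising-type quantum Hall states*, Phys. Rev. B 83 (2011), 075303.

[BL26] J. Boursier and T. Leblé, *Existence of a fluid phase for the two-dimensional one-component plasma*, arXiv:2611.17174.

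[BS25] J. Boursier and S. Serfaty, *Multipole and Berezinskii–Kosterlitz–Thouless transitions in the two-component plasma*, arXiv:2509.09449.

[FJ84] P. J. Forrester and B. Jancovici, *Generalized plasmas and the anomalous quantum Hall effect*, J. Physique Lett. 45 (1984), L583.

[FrS81] J. Fröhlich and T. Spencer, *The Kosterlitz–Thouless transition in two-dimensional Abelian spin systems and the Coulomb gas*, Commun. Math. Phys. 81 (1981), 527–602.

[FS11] P. J. Forrester and C. D. Sinclair, *A generalized plasma and interpolation between classical random matrix ensembles*, J. Stat. Phys. 143 (2011), 326–345.

[GM95] S. M. Girvin and A. H. MacDonald, *Multi-component quantum Hall systems: the sum of their parts and more*, arXiv:cond-mat/9505087.

[Ha83] B. I. Halperin, *Theory of the quantized Hall conductance*, Helv. Phys. Acta 56 (1983), 75–102.

[HB12] E. V. Herland, E. Babaev, P. Bonderson, V. Gurarie, C. Nayak and A. Sudbø, *Screening properties and phase transitions in unconventional plasmas for Ising-type quantum Hall states*, arXiv:1111.0135.

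[LLZ23] G. Lambert, T. Leblé and O. Zeitouni, *Law of large numbers for the maximum of the two-dimensional Coulomb gas potential*, arXiv:2303.09912.

[LS18] T. Leblé and S. Serfaty, *Fluctuations of two dimensional Coulomb gases*, Geom. Funct. Anal. 28 (2018), 443–508.

[Re09] N. Read, *Non-Abelian adiabatic statistics and Hall viscosity in quantum Hall states and $p_x+ip_y$ paired superfluids*, Phys. Rev. B 79 (2009), 045308.

[Th22] E. Thoma, *Overcrowding and separation estimates for the Coulomb gas*, arXiv:2210.05902.
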